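\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}

\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title[Separation of arithmetic surfaces]{Separation and stable spectral rigidity of arithmetic hyperbolic surfaces}
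\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arithmetic hyperbolic surfaces of a given genus form a finite set, and the spectrum of such a surface determines its commensurability class. We show that both facts survive errors of polynomial size, uniformly over all trace fields. Distinct arithmetic surfaces of genus $g$ are at Teichm\"uller distance at least $g^{-C}$, where $C$ is an absolute constant. Two arithmetic surfaces of area at most $V$ are commensurable if their lengths up to $C\log V$, or their first $V^C$ eigenvalues, agree to within $V^{-C}$. One of the two surfaces may be semi-arithmetic of bounded arithmetic dimension and stretch. The proofs use a rigidity theorem for simultaneous approximation between number fields. We also show that the estimates for distances and lengths are sharp up to the value of $C$.
\end{abstract}

\maketitle

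\section{Introduction}

A closed hyperbolic surface is called \emph{arithmetic} if its group is commensurable with the group of norm one elements of an order in a quaternion algebra over a totally real field. Borel \cite{Bor} proved that there are finitely many such surfaces in each genus. Reid \cite{Reid} proved that a surface with the same length spectrum as an arithmetic surface is commensurable with it. We refer to Section~\ref{sec:prelim} for the definitions.

We ask how much error these theorems can tolerate. By the Ehrenpreis conjecture, proved by Kahn and Markovi\'c \cite{KM}, incommensurable surfaces have finite covers which are arbitrarily close to each other. The answer must therefore depend on the genus $g$. D\'oria and Paiva \cite{DP} showed that distinct covers of a \emph{fixed} arithmetic surface $S$ are at Teichm\"uller distance at least $A(S)g^{-240}$. Luo \cite{Luo} showed that the degrees in the Ehrenpreis conjecture can be taken polynomial in the inverse of the distance. He also obtained a polynomial lower bound for covers of two incommensurable arithmetic surfaces with the \emph{same} invariant trace field. On the spectral side, Linowitz, McReynolds, Pollack and Thompson \cite{LMPT} proved that arithmetic surfaces of area less than $V$ are commensurable if their length sets agree \emph{exactly} up to $c_1\exp(c_2V^{130}\log V)$.

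These results leave open whether there is a polynomial bound valid for all arithmetic surfaces at once. The difficulty is that the trace field of a surface of area $V$ can have degree of order $\log V$. The difference of traces from two surfaces can then have degree of order $(\log V)^2$, and Liouville's inequality separates the traces only by $\exp(-C(\log V)^2)$.

We prove that a polynomial bound does hold. As in Reid's theorem, only one of the surfaces has to be arithmetic. Let $\cS(r,L)$ be the class of closed semi-arithmetic surfaces with arithmetic dimension at most $r$ and stretch at most $L$. The arithmetic surfaces form the class $\cS(1,1)$. Denote by $d_T$ the Teichm\"uller distance and by $\cL(S)$ the set of lengths of all closed geodesics of $S$, primitive or not.

\begin{thm}\label{thm1}
For all $r,L\ge1$ there is a constant $C$ with the following property. If $S$ and $S'$ are distinct points of the Teichm\"uller space of genus $g$, with $S$ arithmetic and $S'\in\cS(r,L)$, then $d_T(S,S')\ge g^{-C}$.
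\end{thm}

The next two theorems need no marking, and the genera may differ.

\begin{thm}\label{thm2}
For all $r,L\ge1$ there is a constant $C$ with the following property. Let $S$ be arithmetic and $S'\in\cS(r,L)$, both of area at most $V$. Suppose that every $\ell\le C\log V$ in one of the sets $\cL(S)$, $\cL(S')$ is within $V^{-C}$ of the other set. Then $S$ and $S'$ are commensurable.
\end{thm}

\begin{thm}\label{thm3}
For all $r,L\ge1$ there is a constant $C$ with the following property. Let $S$ be arithmetic and $S'\in\cS(r,L)$, both of area at most $V$. Suppose that their Laplace eigenvalues, listed in increasing order with multiplicity, satisfy $|\lambda_j-\lambda_j'|\le V^{-C}$ for all $j\le V^C$. Then $S$ and $S'$ are commensurable.
\end{thm}

The main tool is Theorem~\ref{thm:approx} in Section~\ref{sec:approx}. It avoids Liouville's inequality in the compositum of the two trace fields. Instead it shows that approximations to many traces of $S$ combine into an exact ring homomorphism, which is forced to be the identity. The theorem applies because trace fields have degree $O(\log V)$. For $\cS(r,L)$ this bound is due to Belolipetsky, Cosac, D\'oria and Teixeira Paula \cite{BCDT}, who deduced it from the arithmetic Margulis lemma \cite{FHR}.

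Theorems~\ref{thm1}--\ref{thm3} are proved in Section~\ref{sec:results}. In Section~\ref{sec:examples} we show that Theorems~\ref{thm1} and~\ref{thm2} are sharp up to the value of $C$, and that the bound on stretch cannot be dropped.

\section{Preliminaries}\label{sec:prelim}

All surfaces $S=\Gamma\backslash\Hyp$ are closed, orientable and hyperbolic. Two surfaces are \emph{commensurable} if they have isometric finite covers. For $\gamma\in\Gamma$ let $\ell(\gamma)$ be the translation length, and put
\[
\tau(\gamma)=2\cosh\ell(\gamma)=\tr(\gamma^2).
\]
The \emph{displacement} of $\gamma$ at $x\in\Hyp$ is $\dist(x,\gamma x)$. It is at least $\ell(\gamma)$.

The numbers $\tau(\gamma)$ generate the \emph{invariant trace field} $k\subset\R$. The group $\Gamma^{(2)}$ generated by the squares spans the \emph{invariant quaternion algebra} $B$ over $k$ (see \cite[Chapter~3]{MR}). Following \cite{SW}, the surface is \emph{semi-arithmetic} if $k$ is a totally real number field and all traces are algebraic integers. Its \emph{arithmetic dimension} is the number $a$ of real places at which $B$ splits. These places give an action of $\Gamma^{(2)}$ on $\Hyp^a$. The \emph{stretch}, defined in \cite{BCDT}, is the infimum of the Lipschitz constants of equivariant maps $\Hyp\to\Hyp^a$, where the product carries the maximum metric.

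A semi-arithmetic surface is arithmetic if and only if $a=1$ \cite{Tak}. Two arithmetic surfaces with the same field $k\subset\R$ and isomorphic algebras $B$ are commensurable \cite[\S8.4]{MR}.

From now on, implied constants depend only on $r$ and $L$ unless we say otherwise. Since every area is at least $4\pi$, such constants can be absorbed into powers of $V$.

\begin{lemma}\label{lem:semi}
Let $S\in\cS(r,L)$ have area at most $V$. Then:
\begin{enumerate}
\item $[k:\Q]=O(\log V)$;
\item every embedding $\sigma$ of $k$ satisfies $|\sigma\tau(\gamma)|\le2e^{L\ell(\gamma)}$, and all but at most $r$ of them satisfy $|\sigma\tau(\gamma)|\le2$;
\item $\sys(S)\ge V^{-O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \cite[Theorem~4.1]{BCDT}. By \cite[Proposition~3.3]{BCDT}, the conjugates of $e^{\ell(\gamma)}$ have absolute value at most $e^{L\ell(\gamma)}$. At a place where $B$ ramifies, traces of elements of norm one lie in $[-2,2]$. This gives (2). For $\gamma\ne1$ the algebraic integer $\tau(\gamma)-2$ is nonzero, so (2) gives $\tau(\gamma)-2\ge4^{-[k:\Q]}e^{-rL\ell(\gamma)}$. Together with (1) this proves (3).
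\end{proof}

The next lemma is a standard consequence of Borel's volume formula (compare \cite[\S3]{BGLS}). We write $d=[k:\Q]$, $D$ for the discriminant of $k$, and $\fd$ for the product of the finite primes ramified in $B$.

\begin{lemma}\label{lem:arith}
Let $S$ be arithmetic of area at most $V$. There is an Eichler order $\cE\subset B$ such that, for $\Lambda=\cE^1/\{\pm1\}$ and $\Gamma_1=\Gamma\cap\Lambda$, the numbers $D$, $\Nm\fd$, $[\Gamma:\Gamma_1]$, $[\Lambda:\Gamma_1]$ and the coarea of $\Lambda$ are at most $V^{O(1)}$.
\end{lemma}

\begin{proof}
By \cite{Bor} (see also \cite[Chapter~11]{MR}), $\Gamma$ lies in the normalizer $\Lambda^*<\mathrm{PSL}(2,\R)$ of an Eichler order $\cE$ of squarefree level $\fn$, and $\Lambda$ has coarea
\[
\frac{8\pi D^{3/2}\zeta_k(2)}{(4\pi^2)^d}\prod_{\fp\mid\fd}(\Nm\fp-1)\prod_{\fp\mid\fn}(\Nm\fp+1).
\]
The reduced norm embeds $\Lambda^*/\Lambda$ into the group of square classes of $k$ which have even valuation outside $\fd\fn$. Hence $[\Lambda^*:\Lambda]\le2^{d+\omega}h_k$, where $\omega$ is the number of primes dividing $\fd\fn$ and $h_k$ is the class number. Every ideal class contains an ideal of norm at most $\sqrt D$, so $h_k\le D\zeta_k(2)$. Therefore
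\[
V\ge D^{1/2}(8\pi^2)^{-d}\prod_{\fp\mid\fd\fn}\frac{\Nm\fp-1}{2}.
\]
Each factor of the product is at least $\frac13\sqrt{\Nm\fp}$. It is at least $\sqrt{\Nm\fp}$ unless $\Nm\fp\le5$, which happens for at most $3d$ primes. As $d=O(\log V)$, we get $D\,\Nm(\fd\fn)\le V^{O(1)}$. Using $\zeta_k(2)\le2^d$, we see that $[\Lambda^*:\Lambda]$ and the coarea of $\Lambda$ are at most $V^{O(1)}$. Finally, $[\Gamma:\Gamma_1]\le[\Lambda^*:\Lambda]$, and the coarea of $\Lambda$ is at least $\pi/21$.
\end{proof}

We denote by $\widetilde\Gamma_1$ the preimage of $\Gamma_1$ in $\cE^1$. The trace of an element of $\cE^1$ lies in $\cO_k$, and its images under the embeddings $\sigma\ne\id$ lie in $[-2,2]$.

\begin{lemma}\label{lem:count}
Let $\Gamma\backslash\Hyp$ have area at most $W$ and systole at least $1/W$, and let $x\in\Hyp$.
\begin{enumerate}
\item For each integer $R\ge1$, at least $ce^{2R}/(R^2W^4)$ elements of $\Gamma$ have displacement at most $2R$ at $x$. Here $c>0$ is absolute.
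\item There are two non-commuting elements of $\Gamma$ with displacement $O(\log W)$ at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\delta_\gamma=\dist(x,\gamma x)$, and let $N$ be the number of $\gamma$ with $\delta_\gamma\le2R$. Let $U$ be the disc of radius $R$ about $x$; its area $|U|$ is at least $e^R$. The Cauchy--Schwarz inequality, applied to the multiplicity of the projection $U\to\Gamma\backslash\Hyp$, gives $\sum_\gamma|U\cap\gamma U|\ge|U|^2/W$.

A point of $U\cap\gamma U$ at distance $s$ from the midpoint of $[x,\gamma x]$ satisfies $\cosh s\cosh(\delta_\gamma/2)\le\cosh R$. Hence $|U\cap\gamma U|\le4\pi e^{R-\delta_\gamma/2}$, and so
\[
\sum_{\delta_\gamma\le2R}e^{-\delta_\gamma/2}\ge\frac{e^R}{4\pi W}.
\]
For $0\le j\le2R$, the number of $\gamma$ with $j-1<\delta_\gamma\le j$ is at most $N$. By packing discs of radius $1/(2W)$, it is also $O(W^2e^j)$. It is therefore $O(\sqrt N\,We^{j/2})$, and the sum above is $O(RW\sqrt N)$. This proves (1).

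Pairwise commuting elements of $\Gamma$ lie in a cyclic group. A cyclic group has at most $4RW+1$ elements with $\delta_\gamma\le2R$, so (2) follows from (1).
\end{proof}

\begin{lemma}\label{lem:traces}
There is an absolute constant $C_0$ such that, if $S$ is arithmetic of area at most $V$ and $X\ge V^{C_0}$, the set
\[
A(X)=\{\tr\gamma\mid\gamma\in\widetilde\Gamma_1,\ |\tr\gamma|\le X\}
\]
has at least $X^{3/5}$ elements.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:count} applies to $\Gamma_1$ with $W=V^{O(1)}$. Fix $x\in\Hyp$ and elements $a,b\in\widetilde\Gamma_1$ with non-commuting images and displacement at most $R_0=O(\log V)$ at $x$. Let $R$ be the largest integer with $2e^{R+R_0/2}\le X$. If $\gamma\in\widetilde\Gamma_1$ has displacement at most $2R$, then $\tr\gamma$, $\tr a\gamma$ and $\tr b\gamma$ belong to $A(X)$.

The matrices $a$ and $b$ have no common eigenvector, so the form $(u,v)\mapsto\tr(uv)$ is nondegenerate on the span of $1,a,b$. Its orthogonal complement is spanned by a matrix $z$ with $\tr z=0$ and $\det z=-\frac12\tr z^2\ne0$. The three traces determine $\gamma$ up to adding a multiple of $z$, and the condition $\det\gamma=1$ leaves at most two possibilities. Thus
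\[
2|A(X)|^3\ge X^2V^{-O(1)}(\log X)^{-2},
\]
and the lemma follows.
\end{proof}

The last lemma of this section says that short geodesics determine a surface. Results of this kind are due to Parlier \cite{Par} and to D\'oria and Paiva \cite{DP}. We need a version for complex representations. The function $\tau=\tr^2/\det-2$ is defined on all of $\mathrm{PGL}(2,\C)$.

\begin{lemma}\label{lem:local}
Suppose that at every point of $\Hyp$ the group $\Gamma$ has two non-commuting elements of displacement at most $R$. Let $\varphi:\Gamma\to\mathrm{PGL}(2,\C)$ be a homomorphism with $\tau(\varphi(\gamma))=\tau(\gamma)$ whenever $\ell(\gamma)\le24R$. Then $\tau(\varphi(\gamma))=\tau(\gamma)$ for all $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
Let $\pi,\pi':\Gamma\to\mathrm{SL}(3,\C)$ be the adjoint representations of the inclusion and of $\varphi$. Their characters are $\tau+1$ and $\tau\circ\varphi+1$.

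Fix $x\in\Hyp$ and non-commuting elements $a,b$ of displacement at most $R$ at $x$. The group $\pi(\langle a,b\rangle)$ is irreducible. By Burnside's theorem there are words $w_1,\dots,w_9$ in $a,b$, of length at most $8$, such that the $\pi(w_i)$ form a basis of $\mathrm M(3,\C)$. The matrices $(\tr\pi(w_iw_j))$ and $(\tr\pi'(w_iw_j))$ are equal. So the $\pi'(w_i)$ also form a basis, and the linear map $\Phi_x:\pi(w_i)\mapsto\pi'(w_i)$ preserves the trace form. Pairing with the $\pi'(w_j)$ shows that
\begin{equation}\label{eq:local}
\Phi_x(\pi(\gamma))=\pi'(\gamma)\quad\text{whenever }\dist(x,\gamma x)\le16R.
\end{equation}
Taking $\gamma=w_iw_j$, we see that $\Phi_x$ is an algebra automorphism.

If $\dist(x,y)\le R$, the words chosen at $y$ have displacement at most $10R$ at $x$, and \eqref{eq:local} gives $\Phi_x=\Phi_y$. Thus $\Phi=\Phi_x$ does not depend on $x$.

Now let $\gamma\in\Gamma$ be arbitrary, and apply \eqref{eq:local} at the point $\gamma x$ to the elements $\gamma w_i\gamma^{-1}$. It follows that $\Phi(\pi(\gamma))$ and $\pi'(\gamma)$ induce the same inner automorphism. So $\Phi(\pi(\gamma))=c\,\pi'(\gamma)$ for a scalar $c$ with $c^3=1$. As $\pi'(\gamma)$ has eigenvalue $1$, the number $c$ is an eigenvalue of $\pi(\gamma)$, and hence is positive. Therefore $c=1$, and the two characters agree.
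\end{proof}

\section{Approximation between number fields}\label{sec:approx}

Let $k\subset\R$ be a totally real field of degree $d$ and discriminant $D$. Let $k'\subset\R$ be a number field of degree $n$, and fix a number
\[
Z\ge\max(2^d,2^n,D).
\]
For $\alpha\in\cO_k$ put $M(\alpha)=\prod_\sigma\max(1,|\sigma\alpha|)$.

Let $h$ denote the absolute logarithmic Weil height. For $m\ge1$, let $\cN(m)$ be the set of real algebraic numbers $\beta$ with
\[
[k'(\beta):k']\le m\quad\text{and}\quad n\,h(\beta)\le m\log Z.
\]
The basic properties of heights \cite[\S1.5]{BG} give the following.
\begin{enumerate}
\item[(N1)] Sums, differences, products and quotients of two elements of $\cN(m)$ lie in $\cN((m+1)^2)$.
\item[(N2)] A nonzero $\beta\in\cN(m)$ satisfies $|\beta|\ge Z^{-m^2}$.
\end{enumerate}

\begin{theorem}\label{thm:approx}
For every $m\ge1$ there is a constant $c$, depending only on $m$, with the following property. Put $X=Z^{60}$. Let $A\subset\cO_k$ be a set of at least $X^{3/5}$ elements $t$ which satisfy $|t|\le X$ and $|\sigma t|\le2$ for $\sigma\ne\id$. Suppose that every element of $A$ is within $Z^{-c}$ of $\cN(m)$.

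If $\alpha\in\cO_k$ and $\beta\in\cN(m)$ satisfy $M(\alpha)\le Z$ and $|\alpha-\beta|\le Z^{-c}$, then $\alpha=\beta$.
\end{theorem}

We will use a fact about lattices. Let $\Omega$ be a lattice in a finite-dimensional normed space, and suppose that every point is within $\mu$ of $\Omega$. Write $\Omega(s)$ for the set of lattice points of norm at most $s$.

\begin{lemma}\label{lem:extend}
The set $\Omega(3\mu)$ generates $\Omega$. Moreover, let $\rho\ge2\mu$, and let $f:\Omega(2\rho)\to\R$ satisfy $f(x+y)=f(x)+f(y)$ whenever $x,y,x+y\in\Omega(2\rho)$. Then $f$ agrees on $\Omega(\rho)$ with a homomorphism $F:\Omega\to\R$.
\end{lemma}

\begin{proof}
Choose a map $p$ from the space to $\Omega$ which commutes with lattice translations, fixes $0$, and moves each point by at most $\mu$. A \emph{chain} is a sequence of points $z_0,\dots,z_N$ in which consecutive points are within $\mu$ of each other. The differences $p(z_i)-p(z_{i-1})$ lie in $\Omega(3\mu)$, which proves the first claim.

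Assign to a chain the sum $\sum_if(p(z_i)-p(z_{i-1}))$. This sum vanishes around any triangle with sides at most $\mu$. In particular, it is unchanged by subdivision. Two chains with the same endpoints can be subdivided and then joined by a linear homotopy made of such triangles. So the sum depends only on the endpoints.

Let $F(x)$ be its value on the chains from $0$ to $x\in\Omega$. Translation and concatenation of chains show that $F$ is additive. For $x\in\Omega(\rho)$, take a chain along the segment $[0,x]$. All the points $p(z_i)$ lie in $\Omega(2\rho)$, so the sum telescopes to $f(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Put $\varepsilon=Z^{-c}$. The numbers $m_1,m_2,m_3$ below depend only on $m$, and $c$ is taken large in terms of them.

\emph{Step 1. Every $\alpha\in\cO_k$ with $M(\alpha)\le Z^7$ is within $\delta=8\varepsilon Z^9$ of a number $f(\alpha)\in\cN(m_1)$.}

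We use a pigeonhole argument familiar from sum--product theory \cite{BKT}. Two distinct elements of $\cO_k$ differ by at least $1$ in some embedding. Hence a box $\{|\sigma x|\le b_\sigma\}$ with all $b_\sigma\ge1$ contains at most $3^d\prod b_\sigma$ elements of $\cO_k$. The numbers $t_1+\alpha t_2$ with $t_1,t_2\in A$ therefore take at most
\[
12^dXM(\alpha)\le XZ^{11}
\]
values. There are at least $X^{6/5}=XZ^{12}$ pairs, so two of them give the same value. We obtain
\[
\alpha=\frac{t_1-t_3}{t_4-t_2},\qquad t_i\in A,\quad t_4\ne t_2.
\]
Taking the norm shows that $|t_4-t_2|\ge4^{-d}\ge Z^{-2}$. Replace each $t_i$ by an element of $\cN(m)$ within $\varepsilon$ of it, and call the resulting quotient $f(\alpha)$. It lies in $\cN(m_1)$ by (N1), and
\[
|\alpha-f(\alpha)|\le2Z^2\cdot2\varepsilon(1+|\alpha|)\le\delta.
\]

\emph{Step 2. On small elements, $f$ agrees with a ring homomorphism.}

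Consider the following two norms on $k\otimes\R$:
\[
\|x\|_1=\frac1d\sum_\sigma|\sigma x|,\qquad\|x\|_2=\Big(\frac1d\sum_\sigma|\sigma x|^2\Big)^{1/2}.
\]
They satisfy $\|x\|_1\le\|x\|_2$ and $\|xy\|_1\le\|x\|_2\|y\|_2$.

Every point is within $\mu=D^{1/d}$ of $\cO_k$ in the norm $\|\cdot\|_2$ (see \cite{BF}). Indeed, a nonzero element of the inverse different has field norm at least $1/D$ in absolute value. So the lattice dual to $\cO_k$ has Euclidean minimal length at least $\sqrt d/\mu$. By Banaszczyk's theorem \cite[Theorem~2.2]{Ban}, the product of this length and the Euclidean covering radius of $\cO_k$ is at most $d/2$, which gives the claim.

Put $\rho=9Z^{2/d}\ge9\mu^2$, and let $\Omega=\cO_k$ with the norm $\|\cdot\|_1$. By the inequality of arithmetic and geometric means, every $x\in\Omega(2\rho)$ satisfies
\[
M(x)\le(1+2\rho)^d\le19^dZ^2\le Z^7.
\]
Thus $f$ is defined on $\Omega(2\rho)$. Consider the numbers
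\[
f(x+y)-f(x)-f(y)\quad\text{and}\quad f(xy)-f(x)f(y),
\]
in each case with all three arguments in $\Omega(2\rho)$. They lie in $\cN(m_2)$ by (N1), and have absolute value at most $4\delta Z^7$. For large $c$ they vanish by (N2).

Lemma~\ref{lem:extend} now gives an additive map $F:\cO_k\to\R$ which equals $f$ on $\Omega(\rho)$. By the same lemma, the elements with $\|x\|_2\le3\mu$ generate $\cO_k$ as a group. These elements and their pairwise products lie in $\Omega(\rho)$. So $F(xy)=F(x)F(y)$ for generators, and hence for all $x,y\in\cO_k$. Since $F(1)\ne0$, the map $F$ is the restriction of an embedding $\sigma:k\to\R$.

\emph{Step 3. The embedding $\sigma$ is the identity.}

Suppose it is not. Let $z\in k\otimes\R$ have $\sigma$-coordinate $3\mu\sqrt d$ and all other coordinates zero. Choose $x\in\cO_k$ with $\|x-z\|_2\le\mu$. Then $\|x\|_2\le4\mu\le\rho$, and each coordinate of $x-z$ has absolute value at most $\mu\sqrt d$. Hence
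\[
|f(x)-x|=|\sigma x-x|\ge\mu\sqrt d\ge1>\delta,
\]
a contradiction. We conclude that $x=f(x)\in\cN(m_1)$ for all $x\in\Omega(\rho)$.

\emph{Step 4. Conclusion.}

Let $M(\alpha)\le Z$. Minkowski's theorem gives a nonzero $u\in\cO_k$ with
\[
|\sigma u|\le\frac{(Z\sqrt D)^{1/d}}{\max(1,|\sigma\alpha|)}\quad\text{for all }\sigma.
\]
Both $u$ and $u\alpha$ lie in $\Omega(\rho)\subset\cN(m_1)$. By (N1) we get $\alpha-\beta\in\cN(m_3)$. For $c>m_3^2$, property (N2) gives $\alpha=\beta$.
\end{proof}

Arithmeticity of $S$ supplies the two hypotheses on $k$ in this theorem: the discriminant is polynomial in the area, and there are many traces with a single large conjugate. We do not have substitutes for them in general, so the following case remains open.

\begin{problem}
Does Theorem~\ref{thm1} hold when both surfaces are only assumed to lie in $\cS(r,L)$?
\end{problem}

\section{Main results}\label{sec:results}

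Throughout this section $S=\Gamma\backslash\Hyp$ is arithmetic, $S'=\Gamma'\backslash\Hyp$ belongs to $\cS(r,L)$, and both have area at most $V$. Their invariant trace fields and algebras are $k,B$ and $k',B'$. We first turn approximate equalities of lengths into exact ones.

\begin{proposition}\label{prop:exact}
For every $K\ge2$ there is $C=C(K,r,L)$ with the following property. Suppose that every $\ell\in\cL(S)$ with $\ell\le C\log V$ is within $V^{-C}$ of $\cL(S')$. If $\ell\in\cL(S)$ and $\ell'\in\cL(S')$ satisfy
\[
\ell\le K\log V\quad\text{and}\quad|\ell-\ell'|\le V^{-C},
\]
then $\ell=\ell'$. Moreover, $k\subset k'$.
\end{proposition}

\begin{proof}
Let $n=[k':\Q]$. By Lemmas~\ref{lem:semi} and~\ref{lem:arith}, there is $K_1=K_1(K,r,L)$ such that $Z=V^{K_1}$ satisfies
\[
Z\ge\max(2^dV^K,\ 2^n,\ D,\ V^{C_0}).
\]
Put $X=Z^{60}$, and let $A=A(X)$ be the set from Lemma~\ref{lem:traces}.

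Let $\ell'\in\cL(S')$ with $\ell'\le2\log X+1$. The number $2\cosh\ell'$ is an integer of $k'$, and $(2\cosh(\ell'/2))^2=2\cosh\ell'+2$. Lemma~\ref{lem:semi}(2) shows that $2\cosh\ell'$ and $\pm2\cosh(\ell'/2)$ lie in $\cN(m)$, where $m$ depends only on $r$ and $L$. Let $c=c(m)$ be given by Theorem~\ref{thm:approx}.

An element of $A$ is either $\pm2\in\cN(m)$, or is $\pm2\cosh(\ell/2)$ with $\ell\in\cL(S)$ and $\ell\le2\log X$. If $C$ is large in terms of $K_1$ and $c$, the hypothesis puts every such element within $Z^{-c}$ of $\cN(m)$.

Now let $\ell$ and $\ell'$ be as in the statement, and put $\alpha=2\cosh\ell$ and $\beta=2\cosh\ell'$. Then $M(\alpha)\le2^de^\ell\le Z$, and $|\alpha-\beta|\le Z^{-c}$ for large $C$. Theorem~\ref{thm:approx} gives $\alpha=\beta$.

Finally, the area of an embedded disc shows that $\sys(S)\le2\log V$. So $\alpha=2\cosh\sys(S)$ lies in $k'$. This number generates $k$, because it exceeds $2$ while $|\sigma\alpha|\le2$ for all $\sigma\ne\id$.
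\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Put $V=4\pi(g-1)\le g^4$. By Lemmas~\ref{lem:semi} and~\ref{lem:count}, the group $\Gamma$ satisfies the hypothesis of Lemma~\ref{lem:local} with $R=O(\log V)$. Choose $K\ge2$ with $24R\le K\log V$, and let $C$ be given by Proposition~\ref{prop:exact}. We may assume that $C\ge K$.

Let $\varphi:\Gamma\to\Gamma'$ be the isomorphism given by the markings. Wolpert's inequality \cite[Theorem~6.4.3]{Bus} states that
\begin{equation}\label{eq:wolpert}
\big|\log\ell(\varphi(\gamma))-\log\ell(\gamma)\big|\le2d_T(S,S')\quad\text{for }\gamma\ne1.
\end{equation}
Suppose that $d_T(S,S')\le V^{-C'}$, where $C'$ is large in terms of $C$. Then $|\ell(\varphi(\gamma))-\ell(\gamma)|\le V^{-C}$ whenever $\ell(\gamma)\le C\log V$. By Proposition~\ref{prop:exact}, the two lengths are equal whenever $\ell(\gamma)\le24R$. By Lemma~\ref{lem:local}, they are equal for all $\gamma$. Hence $S$ and $S'$ are the same point of Teichm\"uller space.
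\end{proof}

Finite covers of a surface in $\cS(r,L)$ belong to $\cS(r,L)$. We therefore obtain a lower bound for the Ehrenpreis problem in which the exponent does not depend on the surfaces or their fields.

\begin{corollary}
Let $S_0$ be arithmetic, and let $S_0'\in\cS(r,L)$ be incommensurable with $S_0$. If finite covers of $S_0$ and $S_0'$ of genus $g$ are within Teichm\"uller distance $\varepsilon$, then $g\ge\varepsilon^{-1/C}$, where $C=C(r,L)$.
\end{corollary}

For Theorem~\ref{thm2} we follow Reid's strategy of recovering first the field and then the algebra. The algebra is detected by short geodesics which split at a given prime.

\begin{lemma}\label{lem:split}
Let $\fp$ be a finite prime of $k$ at which $B$ is unramified. There is $\gamma\in\widetilde\Gamma_1$ with $\ell(\gamma)=O(\log(V\Nm\fp))$ such that $\tr(\gamma)^2-4$ is a nonzero square in $k_\fp$.
\end{lemma}

\begin{proof}
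Put $W=V\Nm\fp$ and $m=[\cE^1:\widetilde\Gamma_1]\le V^{O(1)}$. Let $v$ be the valuation at $\fp$, and let $i$ be minimal with $\Nm\fp^i>4m$. There are units $u_0,\dots,u_m$ of $\cO_\fp$ with $u_a\not\equiv\pm u_b\pmod{\fp^i}$ for $a\ne b$. Put $\fq=\fp^{4i+2v(2)}$, so that $\Nm\fq\le4^d(4m\Nm\fp)^4$.

The group $\Delta=\cE^1\cap(1+3\fq\cE)$ has index at most $(3^d\Nm\fq)^4\le W^{O(1)}$ in $\cE^1$. For $\eta\in\Delta$ with $\eta\ne1$, the number $2-\tr\eta$ is the reduced norm of $\eta-1$. Since $B$ is a division algebra, this is a nonzero element of $9\cO_k$. Therefore $|2-\tr\eta|\ge9^d/4^{d-1}\ge9$. It follows that $Y=\Delta\backslash\Hyp$ is a closed surface of area at most $W^{O(1)}$ and systole greater than $2$.

Congruence surfaces satisfy $\lambda_1\ge3/16$, by the theorems of Jacquet--Langlands and Gelbart--Jacquet (see \cite{Vig}). By Buser's inequality \cite{Bus82}, the Cheeger constant of $Y$ is bounded below by an absolute constant. So discs in $Y$ grow exponentially, starting from an embedded unit disc, until they contain half of the area. Hence $Y$ has diameter $O(\log W)$. Fix $x\in\Hyp$. Every coset of $\Delta$ in $\cE^1$ then contains an element of displacement $O(\log W)$ at $x$.

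Identify $B_\fp$ with $\mathrm M(2,k_\fp)$ so that $\cE_\fp$ contains the integral diagonal matrices. By strong approximation there are $\eta_0,\dots,\eta_m\in\cE^1$ with
\[
\eta_a\equiv\diag(u_a,u_a^{-1})\pmod{\fq\cE_\fp}.
\]
After multiplying by elements of $\Delta$, we may assume that they have displacement $O(\log W)$ at $x$. Two of them lie in the same coset of $\widetilde\Gamma_1$, say $\gamma=\eta_a^{-1}\eta_b\in\widetilde\Gamma_1$ with $a\ne b$. For $w=u_b/u_a$ we have
\[
\tr(\gamma)^2-4\equiv(w-w^{-1})^2\pmod\fq,\qquad v(w-w^{-1})\le2i-2.
\]
So $(\tr(\gamma)^2-4)/(w-w^{-1})^2$ lies in $1+4\fp\cO_\fp$, and is a square by Hensel's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $K$ be large in terms of $r$ and $L$. Let $C\ge K+1$ be given by Proposition~\ref{prop:exact} for $K+1$. The hypothesis then implies that $k\subset k'$ and
\begin{equation}\label{eq:same}
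\cL(S)\cap[0,K\log V]=\cL(S')\cap[0,K\log V].
\end{equation}
At every point, $\Gamma'$ has two non-commuting elements of displacement at most $R=O(\log V)$. We may assume that $24R\le K\log V$.

We first show that $k'=k$. Let $\sigma$ be an automorphism of $\C$ which fixes $k$ pointwise. By \eqref{eq:same}, it fixes $\tau(\gamma)$ for all $\gamma\in\Gamma'$ with $\ell(\gamma)\le24R$. Apply Lemma~\ref{lem:local} to $\Gamma'$ and the homomorphism $\gamma\mapsto\sigma(\gamma)$. It shows that $\sigma$ fixes every $\tau(\gamma)$, so $k'\subset k$.

Next we show that $S'$ is arithmetic. Take non-commuting elements of $\Gamma'$ with displacement at most $R$ at some point, and let $u,v$ be their squares. By \cite[\S3.6]{MR},
\[
B'\cong\left(\frac{\tr(u)^2-4,\ \tr[u,v]-2}{k}\right).
\]
By \eqref{eq:same}, the numbers $\tr u$ and $\tr([u,v])^2-2$ are values of $\tau$ on $\Gamma$. So every $\sigma\ne\id$ maps $\tr u$ and $\tr[u,v]$ into $[-2,2]$. Both entries of the symbol are nonzero, and hence both become negative under $\sigma$. Thus $B'$ ramifies at all $\sigma\ne\id$, and $S'$ is arithmetic.

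It remains to compare the finite ramification of $B$ and $B'$. The roles of $S$ and $S'$ are now symmetric, so suppose that $\fp$ ramifies in $B'$ but not in $B$. Lemma~\ref{lem:arith} gives $\Nm\fp\le V^{O(1)}$. Let $\gamma$ be given by Lemma~\ref{lem:split}, and put $t=\tr\gamma$. As $K$ is large, \eqref{eq:same} provides $\gamma'\in\Gamma'$ with $\ell(\gamma')=\ell(\gamma)$. The non-central element $\gamma'^2\in B'$ has norm one and trace $t^2-2$. Its characteristic polynomial has discriminant $t^2(t^2-4)$, and so splits over $k_\fp$. This is impossible in the division algebra $B'_\fp$. Therefore $B\cong B'$, and the surfaces are commensurable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $C_1$ be the constant of Theorem~\ref{thm2}, and put $T=C_1\log V$. We verify the hypothesis of that theorem. Let $s\le1$ be a lower bound for both systoles; by Lemma~\ref{lem:semi} we may take $s=V^{-O(1)}$. Suppose that one surface has a length $\ell\le T$ which is not within $V^{-C_1}$ of any length of the other.

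Fix a smooth even function $\psi\ge0$ supported in $(-1,1)$, with $\psi(0)=1$. For $0<\eta<\min(s/2,V^{-C_1})$ put
\[
G(u)=\psi\Big(\frac{u-\ell}\eta\Big)+\psi\Big(\frac{u+\ell}\eta\Big),\qquad
H(\lambda)=\int_\R G(u)\cos\Big(u\sqrt{\lambda-\tfrac14}\Big)du.
\]
The Selberg trace formula \cite[Chapter~9]{Bus} reads
\[
\sum_jH(\lambda_j)=-\frac{\mathrm{area}}{4\pi}\int_\R\frac{G'(u)}{\sinh(u/2)}\,du+\sum_{[\gamma]\ne1}\frac{\ell(\gamma_0)\,G(\ell(\gamma))}{2\sinh(\ell(\gamma)/2)},
\]
where $\gamma_0$ is the primitive root of $\gamma$. Integration by parts shows that the first term on the right is $O(V\eta/s^2)$. The second term is at least $se^{-T/2}$ for one surface and zero for the other. For a suitable $\eta=V^{-O(1)}$ we obtain
\begin{equation}\label{eq:gap}
\Big|\sum_j\big(H(\lambda_j)-H(\lambda_j')\big)\Big|\ge\tfrac12se^{-T/2}.
\end{equation}

We now bound the left side from above. For $\lambda\ge0$ we have
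\[
|H'(\lambda)|\le\int_\R G(u)\,u^2\cosh(u/2)\,du=O(e^T).
\]
For $\lambda\ge1$, four integrations by parts give $H(\lambda)=O(\eta^{-3}\lambda^{-2})$.

For $\rho\le s/4$, each surface is covered with bounded multiplicity by $O(V/\rho^2)$ embedded discs of radius $\rho$. By the Poincar\'e inequality, a function with mean zero on each disc has Rayleigh quotient at least a constant times $\rho^{-2}$. The min--max principle gives an absolute $c>0$ such that $\lambda_j,\lambda_j'\ge cj/V$ for $j\ge V/(cs^2)$.

Hence, for large $J$, the terms with $j>J$ contribute $O(\eta^{-3}V^2/J)$ to \eqref{eq:gap}. We choose $J=V^{O(1)}$ so that this is less than $\frac14se^{-T/2}$. If $J\le V^C$, the remaining terms contribute $O(Je^TV^{-C})$. For large $C$ this contradicts \eqref{eq:gap}.
\end{proof}

\section{Surfaces which are close but not commensurable}\label{sec:examples}

We now check that the estimates have the right order. Fix two incommensurable arithmetic surfaces $S_0$ and $S_0'$.

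By Luo's theorem \cite{Luo}, there is a constant $\kappa$ such that, for small $\varepsilon$, these surfaces have covers of degree at most $\varepsilon^{-\kappa}$ within Teichm\"uller distance $\varepsilon$. The covers are never isometric. So for some $c>0$ and infinitely many $g$, there are arithmetic surfaces of genus $g$ with $0<d_T\le g^{-c}$. By \eqref{eq:wolpert}, their lengths of size $O(\log V)$ agree to within a fixed negative power of $V$. Thus the bounds $g^{-C}$ in Theorem~\ref{thm1} and $V^{-C}$ in Theorem~\ref{thm2} cannot be replaced by $g^{-o(1)}$ and $V^{-o(1)}$.

The cutoff in Theorem~\ref{thm2} cannot be replaced by $o(\log V)$ either. Principal congruence covers have systole at least a constant times the logarithm of their area \cite{KSV}. For large $V$, both $S_0$ and $S_0'$ have such covers with area between $V^{1/2}$ and $V$. Their length sets are empty below a constant multiple of $\log V$.

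Finally, all three theorems fail without the bound on stretch, already for $r=2$.

\begin{proposition}
Let $S=\Gamma\backslash\Hyp$ be an arithmetic surface with $\Gamma<\cE^1/\{\pm1\}$ for an order $\cE$. Then $S$ is a limit of non-arithmetic semi-arithmetic surfaces of arithmetic dimension two.
\end{proposition}

\begin{proof}
Let $\gamma\in\cE^1$ represent a separating simple closed geodesic, and write $\Gamma=\Gamma_a*_{\langle\gamma\rangle}\Gamma_b$. Choose a totally real quadratic extension $k_1$ of $k$ in which $\tr(\gamma)^2-4$ is not a square. Exactly two real places of $k_1$ split in $k_1(\gamma)$, namely those above the identity. By Dirichlet's theorem, the units of relative norm one in $\cO_{k_1}[\gamma]$ form a group of rank two.

This group acts on the axis of $\gamma$ by translations, with kernel $\{\pm1\}$. So it contains elements $u_n$ whose translation lengths are nonzero and tend to $0$. The groups $\langle\Gamma_a,u_n\Gamma_bu_n^{-1}\rangle$ are Fenchel--Nielsen twists of $\Gamma$, and they converge to $\Gamma$. They lie in the norm one group of an order of $B\otimes_kk_1$, an algebra which splits at exactly two real places. Hence they are semi-arithmetic, of arithmetic dimension at most two. The arithmetic points of Teichm\"uller space form a closed discrete set by Borel's finiteness theorem, so only finitely many of these groups are arithmetic.
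\end{proof}

\end{document}
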